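# The Wiener criterion at infinity under the elliptic Harnack inequality alone

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hao proved a Wiener criterion for $p$-massive sets on weighted graphs satisfying volume doubling, a Poincaré inequality and an ellipticity condition on the weights. We prove the same criterion, for every $p>1$, on every weighted graph of bounded degree that satisfies the elliptic Harnack inequality. The proof gives a two-sided Wolff potential estimate, which turns out to be equivalent to the Harnack inequality. For elliptic weights we also characterize the Harnack inequality by two conditions on capacity. Consequently it is stable under bounded perturbations of such weights for every $p>1$, and the perturbations do not change the massive sets.

## 1. Introduction

Fix $p>1$ and put $q=1/(p-1)$. Throughout, $(V,\mu)$ is an infinite connected graph of bounded degree with arbitrary edge weights $\mu_{xy}=\mu_{yx}>0$. Put $\mu(x)=\sum_{y\sim x}\mu_{xy}$. Closed balls and spheres in the graph metric $d$ are denoted by $B(x,r)$ and $S(x,r)$. If $B=B(x,r)$, then $KB=B(x,Kr)$. All functions are defined on the whole of $V$.

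Let $\mathcal E_U(f)$ be the sum of $\mu_{xy}|f(x)-f(y)|^p$ over the edges with at least one endpoint in $U$, and let $\mathcal E=\mathcal E_V$. Put
$$\sigma_u(x)=\sum_{y\sim x}\mu_{xy}|u(x)-u(y)|^{p-2}(u(x)-u(y)),\qquad \sigma_u(U)=\sum_{x\in U}\sigma_u(x).$$
We call $u$ *harmonic*, *superharmonic* or *subharmonic* in $U$ if $\sigma_u=0$, $\sigma_u\ge0$ or $\sigma_u\le 0$ there. For finite sets $F\subset D$, let
$$\operatorname{cap}(F,D)=\min\{\mathcal E(f): f=1\text{ on }F,\ f=0\text{ off }D\},$$
and let $e_F^D$ be the minimizer. Write $\kappa(x,r)=\operatorname{cap}(B(x,r),B(x,2r))$.

A set $\Omega$ is *massive* if some function $u$ is harmonic in $\Omega$, satisfies $0<u<1$ in $\Omega$, and equals $1$ off $\Omega$. Given $o\in V$ and $A=V\setminus\Omega$, put
$$B_n=B(o,2^n),\qquad \kappa_n=\kappa(o,2^n),\qquad W_n=\left(\frac{\operatorname{cap}(A\cap B_n,B_{n+1})}{\kappa_n}\right)^{q}.$$

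### Previous results

For $p=2$, Wiener's test is due to Itô and McKean [IM] on $\mathbb Z^d$. See [DS, Theorem 4.1] for graphs satisfying the parabolic Harnack inequality.

For general $p$, Hao [Ha] proved that an infinite connected set $\Omega$ is massive if and only if $\sum W_n<\infty$ for some $o\in\Omega$. The hypotheses are that, for all balls $B$ of radius $r>0$ and all $f$,
$$\mu(2B)\le C\mu(B),\tag{VD}$$
$$\frac1{\mu(B)}\sum_{x\in B}|f(x)-f_B|\mu(x)\le Cr\Big(\frac1{\mu(2B)}\sum_{x,y\in2B}\mu_{xy}|f(x)-f(y)|^p\Big)^{1/p},\tag{P$_p$}$$
where $f_B$ is the $\mu$-average, and that
$$\mu_{xy}\ge\mu(x)/p_0\quad\text{whenever }x\sim y.\tag{$p_0$}$$
One of the two implications is proved there without $(p_0)$. Note that (VD) with $r=1/2$ forces bounded degree.

The nonlinear criterion rests on the Wolff potential estimates of Kilpeläinen and Malý [KM]. The most general version I know is due to Yang ([Y1, Theorem 3.12]; see also [Y2]), for $p$-energies on metric measure spaces. Besides the elliptic Harnack inequality, it assumes volume doubling, two-sided capacity bounds, and either linear local connectivity or a Harnack inequality on annuli.

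For $p=2$, Barlow and Murugan [BM], building on [Ba], proved that the elliptic Harnack inequality implies hitting estimates and metric doubling, and that it is stable. Their arguments use the symmetry of the Green function and the Markov property, which are unavailable for $p\ne2$.

### New results

Our hypothesis is the elliptic Harnack inequality.

**(H)** There are an integer $K\ge2$ and a constant $H\ge 2$ such that $\max_Bh\le H\min_Bh$ whenever $B$ is a ball of radius at least $1$ and $h\ge0$ is harmonic in $KB$.

Constants below depend only on $p$, the degree bound and the constants in the hypotheses.

**Theorem A (Wiener criterion).** Assume (H). Let $\Omega\subset V$ and $o\in V$ be arbitrary. Then
$$\Omega\text{ has a massive component}\iff\sum_{n\ge1}W_n<\infty .$$
Moreover, there is a constant $n_0$ such that, if $A\cap B_{n_0}=\emptyset$ and $N\ge n_0$, then
$$e_{A\cap B_N}^{B_{N+1}}(o)\asymp\min\Big\{1,\sum_{n\le N}W_n\Big\}.\tag{1}$$

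**Theorem B (Wolff estimate).** Condition (H) holds if and only if there is $n_0$ such that
$$u(o)\asymp\min_{B_N}u+\sum_{n=n_0}^N\Big(\frac{\sigma_u(B_n)}{\kappa_n}\Big)^q\tag{2}$$
uniformly over $o\in V$, $N\ge n_0$, and functions $u\ge0$ that are superharmonic in $B_{N+1}$ and harmonic in $B_{n_0}$.

Condition (H) can be checked by capacities alone. We use a doubling condition and a Poincaré inequality for capacity.

**(CD)** There are $C,\theta>0$ such that, for all $x$ and $\frac12\le r\le R$,
$$\kappa(x,R)\le C(R/r)^\theta\operatorname{cap}(B(x,r),B(x,8R)).$$

**(CP)** There are $C_P$ and an integer $K\ge2$ such that, for all balls $B$ of radius at least $1$, all $f$ and all $a<b$,
$$\min\big\{\operatorname{cap}(\{f\le a\}\cap B,KB),\ \operatorname{cap}(\{f\ge b\}\cap B,KB)\big\}\le \frac{C_P\,\mathcal E_{KB}(f)}{(b-a)^{p}}.$$

**Theorem C.** Conditions (CD) and (CP) together imply (H). Under $(p_0)$, they are equivalent to (H).

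**Corollary D.**

1. Conditions (VD) and (P$_p$) imply (H). Hence both directions of Hao's theorem hold without $(p_0)$.
2. Suppose $(V,\mu)$ satisfies $(p_0)$ and (H), and let $\mu'_{xy}\asymp\mu_{xy}$. Then $(V,\mu')$ satisfies (H) and has the same massive sets.

To my knowledge, Theorems A–C and the stability of (H) are new for $p\ne2$. Section 6 shows that Theorem A covers graphs that are not volume doubling. It also shows that neither (CD) nor (CP) alone implies the criterion. We do not claim that (H) is necessary for the qualitative criterion.

The main new step is Proposition 5, which derives a growth lemma for superharmonic functions from (H) alone.

## 2. Elementary facts

Let $D$ be finite and write $\nabla f=f(x)-f(y)$ on an edge $xy$. For finitely supported $\varphi$,
$$\sum_x\varphi(x)\sigma_u(x)=\sum_{\text{edges}}\mu_{xy}|\nabla u|^{p-2}\nabla u\,\nabla\varphi.\tag{3}$$
In particular, $\sigma_u(D)$ depends only on the values of $u$ at the endpoints of edges leaving $D$.

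**Comparison.** By convex minimization, one can prescribe $\sigma_u$ in $D$ and $u$ off $D$. If $\sigma_u\le\sigma_v$ in $D$ and $u\le v$ on the outer boundary of $D$, then $u\le v$ in $D$. This follows from (3) with $\varphi=(u-v)_+1_D$.

If $u\le v$ and $u(x)=v(x)$, then $\sigma_u(x)\ge\sigma_v(x)$, with strict inequality unless $u=v$ at all neighbours of $x$. This gives the strong maximum principle. It also shows that harmonic replacement on a finite set, which lowers a superharmonic function, keeps it superharmonic.

**Maxima and minima.** We have $|\nabla\sup_if_i|^p\le\sum_i|\nabla f_i|^p$, and likewise for infima. Hence $\operatorname{cap}(\cdot,D)$ is subadditive, and
$$\operatorname{cap}(F,D\cap D')\le\operatorname{cap}(F,D)+\operatorname{cap}(F,D').\tag{4}$$

**Potentials.** A *potential in $D$* is a function $v\ge0$ that is superharmonic in $D$ and vanishes off $D$. Its *mass* is
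$$m(v)=\sigma_v(D)=\sum_{x\in D,\,y\notin D}\mu_{xy}v(x)^{p-1}.$$
The function $e_F^D$ is a potential of mass $\operatorname{cap}(F,D)$, and it is harmonic in $D\setminus F$. Comparing $v$ with a multiple of $e_F^D$ gives
$$(\min_Fv)^{p-1}\operatorname{cap}(F,D)\le m(v).\tag{5}$$
Suppose that $\rho$ is an integer, $B(x,\rho)\subset D$, and $v$ is harmonic in $D\setminus B(x,\rho)$. Then $v\le(\max_{S(x,\rho)}v)\,e_{B(x,\rho)}^D$ on $\{d(x,\cdot)\ge\rho\}$, so
$$m(v)\le\big(\max_{S(x,\rho)}v\big)^{p-1}\operatorname{cap}(B(x,\rho),D).\tag{6}$$

A set is *$s$-separated* if its distinct points are at distance greater than $s$. The closed $s$-neighbourhood of $F$ is denoted by $F^{+s}$.

## 3. A growth lemma from the Harnack inequality

Assume (H) in this section. Harmonic replacement is used to derive ordinary Poincaré inequalities in [EK, Y2]. It also gives the capacitary one.

**Lemma 1.** Condition (CP) holds, with the same $K$ and with $C_P=(4H)^p$.

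*Proof.* By truncation and scaling, assume $a=0$, $b=1$ and $0\le f\le1$. Let $h$ be the harmonic replacement of $f$ in $KB$. Then $f-h$ vanishes off $KB$, and $\mathcal E(f-h)\le2^p\mathcal E_{KB}(f)$.

By (H), either $h\ge1/(2H)$ on $B$ or $1-h\ge1/(2H)$ on $B$. So $|f-h|\ge1/(2H)$ on $\{f=0\}\cap B$ or on $\{f=1\}\cap B$. Use $\min\{1,2H|f-h|\}$ as a test function. ∎

**Lemma 2 (chains).** Let $h\ge0$ and let $\gamma_0,\dots,\gamma_\ell$ be a path.

(a) If $s\ge K$ and $h$ is harmonic in $\gamma^{+s}$, then $h(\gamma_0)$ and $h(\gamma_\ell)$ differ by a factor at most $H^{1+2K\ell/s}$.

(b) Let $s$ be an integer with $4K\le s\le\ell$. If $h$ is harmonic in $B(\gamma_j,j/4)$ for $s\le j\le\ell$, then $h(\gamma_s)$ and $h(\gamma_\ell)$ differ by a factor at most $(2\ell/s)^\alpha$, where $2^\alpha=H^{1+8K}$.

*Proof.* For (a), apply (H) in steps of length $\lfloor s/K\rfloor\ge s/(2K)$. For (b), apply (a) on each range $2^is\le j\le2^{i+1}s$. ∎

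For an integer $s$, let $G(s,\Lambda)$ be the following statement: for every $z$ and every $u\ge0$ superharmonic in $B(z,8s)$,
$$\min_{B(z,s)}u\le\Lambda\min_{B(z,2s)}u.$$
We show that a packing bound implies growth (Lemma 3), and that growth implies a packing bound (Lemma 4). The exponents in both lemmas depend only on $p,K,H$. This allows an induction on scales to close.

Call $B(z,s)$ *$N$-good* if each of its $s/4$-separated subsets has at most $N$ points.

**Lemma 3.** Let $s\ge4K$ be an integer and let $r\ge(N+2)s$. If $B(x,r)$ contains an $N$-good ball $B(z,s)$, then
$$e_{B(x,r)}^{B(x,8r)}\ge c_N(s/r)^\alpha\quad\text{on }B(x,2r),$$
where $c_N>0$ depends only on $N,K,H$.

*Proof.* Put $S=S(z,s)$ and $R_j=\{s/2<d(z,\cdot)\le js\}$. For $j\ge2$, the components of $R_j$ partition $S$. Points in different classes are more than $s/4$ apart, so there are at most $N$ classes. The partitions become coarser as $j$ grows. Hence $R_j$ and $R_{j+1}$ give the same partition for some $j$ with $2\le j\le N+1$. Fix this $j$.

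Let $g=e_{\{z\}}^{B(z,(j+1)s)}$. It is positive and harmonic in $B(z,(j+1)s)\setminus\{z\}$. Let $Y$ be a maximal $s/4$-separated subset of $R_1$, so that $|Y|\le N$.

Every point of $R_j$ is joined to $Y$ by a path of length at most $js$ inside $\{s/4<d(z,\cdot)\le js\}$: move towards $z$ until reaching $R_1$, and then move to a nearest point of $Y$. Put $b=(1+8K(N+1))\log H$. By Lemma 2(a), every value of $\log g$ on $R_j$ is within $b$ of one of $N$ numbers. Also, $\log g$ changes by at most $b$ along each edge of $R_j$. Therefore $\log g$ oscillates by at most $4bN$ on each component of $R_j$.

Let $s<d(z,y)\le2s$, and let $U$ be the component of $R_{j+1}$ containing $y$. The geodesic from $y$ to $z$ meets $S$. By the choice of $j$, all of $U\cap S$ therefore lies in the component of $R_j$ containing $y$. So $g\le e^{4bN}g(y)$ on $U\cap S$.

Let $h=e_{B(z,s)}^{B(x,8r)}$. Each outer boundary point of $U\setminus B(z,s)$ either lies in $U\cap S$, where $h=1$, or is a zero of $g$. Comparison gives $g\le e^{4bN}g(y)h$ on $U\setminus B(z,s)$. Evaluating at $y$ shows that $h\ge e^{-4bN}$ on $B(z,2s)$.

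Finally, apply Lemma 2(b), with $2s$ in place of $s$, to geodesics from $z$. This gives $h\ge e^{-4bN}(3r/s)^{-\alpha}$ on $B(x,2r)$. Since $h\le e_{B(x,r)}^{B(x,8r)}$, the lemma follows. ∎

The decomposition into shells in the next proof follows [BM, Section 3]. Their probabilistic counting is replaced by Lemma 1 and (4).

**Lemma 4.** There are $C_*,\beta$, depending only on $p,K,H$, with the following property. If $s\ge4K$, $r\ge s$ and $G(s,\Lambda)$ holds, then every $40Ks$-separated subset of $B(x,r)$ has at most $C_*(\Lambda r/s)^\beta$ points.

*Proof.* Put $a=H^{-1-6K}\Lambda^{-1}(s/r)^{2\alpha}$. Let $\gamma_0,\dots,\gamma_\ell$ be a geodesic with $8s\le\ell\le r$. Suppose that a finite set $D'$ contains $B(\gamma_j,8s+\min\{j,\ell-j\}/4)$ for every $j$. We claim that
$$h:=e_{B(\gamma_0,s)}^{D'}\ge a\quad\text{on }B(\gamma_\ell,s).\tag{7}$$
Indeed, $h(\gamma_{2s})\ge1/\Lambda$ by $G(s,\Lambda)$. Apply Lemma 2(b) from each end of the geodesic to its midpoint. This gives $h(\gamma_{\ell-2s})\ge\Lambda^{-1}(s/r)^{2\alpha}$. Lemma 2(a), for paths of length at most $3s$ inside $B(\gamma_\ell,2s)$, then gives (7).

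At most one point of the separated set lies in $B(x,20Ks)$. The others lie in at most $r/s$ shells $\{t\le d(x,\cdot)<t+s\}$ with integer $t\ge20Ks$. Let $z_1,\dots,z_n$ be the points in one shell. Put
$$D=B(x,t-2s),\qquad U_i=B(z_i,16Ks),\qquad D_i=D\cup U_i,\qquad f=e_{B(x,s)}^D.$$
The sets $U_i$ are disjoint, and no edge meets two of them.

Choose a geodesic from $z_i$ to $x$, and let $y_i$ be its vertex at distance $15s$ from $z_i$. The ball of radius $8s+j/4$ about the $j$-th vertex lies in $U_i$ if $j\le15s$, and in $D$ if $j\ge15s$. So (7) gives
$$f\ge a\ \text{ on }B(y_i,s),\qquad e_{B(y,s)}^{D_i}\ge a\ \text{ on }B(x,s)\quad\text{for }y\in\{y_i,z_i\}.$$
By (5), for both choices of $y$,
$$a^{p-1}\operatorname{cap}(B(x,s),D_i)\le\operatorname{cap}(B(y,s),D_i)\le\operatorname{cap}(B(y,s),U_i).$$
Since $f=0$ on $B(z_i,s)$, Lemma 1 on the ball $B(z_i,16s)$ yields
$$\operatorname{cap}(B(x,s),D_i)\le C_Pa^{1-2p}\mathcal E_{U_i}(f).$$
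For $i\ne j$ we have $D_i\cap D_j=D$. By (4), the left side is therefore at least $\mathcal E(f)/2$ for all but at most one $i$. Summing over those $i$ gives $n\le1+2C_Pa^{1-2p}$. ∎

**Proposition 5 (growth lemma).** There are $r_1$ and $\Lambda$ such that $G(r,\Lambda)$ holds for every integer $r\ge r_1$.

*Proof.* Put $Q=320K$ and $s_k=4KQ^k$. Choose an integer $N\ge2Q^{(\alpha+1)\beta}$ so large that every ball of radius $s_0$ is $N$-good. This is the only use of bounded degree in Theorems A and B. Set
$$r_1=(N+2)s_0,\qquad C_N=c_N^{-1}\big((N+2)^2Q\big)^\alpha.$$
Choose an integer $m\ge1$ with $2^m>C_*(2C_N)^\beta$, and put $\Lambda=C_NQ^{m\alpha}$. Then
$$N^m>C_*(2\Lambda Q^m)^\beta.\tag{8}$$

We use induction on $r\ge r_1$. By Lemma 3 and comparison, it suffices to find in each ball $B(x,r)$ an $N$-good ball of some radius $s_i$ with
$$N+2\le r/s_i\le(N+2)^2Q^{m+1}.$$
Let $k$ be maximal with $(N+2)s_k\le r$. If $s_k<Q^mr_1$, the ball $B(x,s_0)$ works.

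Otherwise $r_1\le s_{k-m}<r$, so $G(s_{k-m},\Lambda)$ holds by induction. Suppose that no suitable good ball exists. We build a tree of points with root $x$. To each point $z$ of generation $j<m$, assign $N$ children forming an $s_{k-j}/4$-separated subset of $B(z,s_{k-j})$. All descendants of $z$ stay within distance $2s_{k-j}$ of $z$. In particular, the balls used lie in $B(x,3s_k)\subset B(x,r)$. They are therefore not $N$-good, and the construction can be carried out.

If two points of generation $m$ have their last common ancestor in generation $j$, their distance exceeds
$$s_{k-j}/4-4s_{k-j-1}\ge s_{k-j}/8\ge40Ks_{k-m}.$$
So $B(x,2s_k)$ contains a $40Ks_{k-m}$-separated set of $N^m$ points. By (8), this contradicts Lemma 4. ∎

We will use Proposition 5 in the following form. Let $s\ge r_1$ be an integer. Suppose every point of $F$ is joined to $y\in F$ by a path in $F$ of length at most $Ms$. Iterating along these paths gives
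$$\min_{B(y,s)}u\le C_M\min_Fu\qquad\text{if }u\ge0\text{ is superharmonic in }F^{+8s}.\tag{9}$$
Taking $u=e_{B(y,s)}^D$ and using (5), we get
$$\operatorname{cap}(F,D)\le C_M\operatorname{cap}(B(y,s),D)\qquad\text{if }D\supset F^{+8s}\text{ is finite}.\tag{10}$$

## 4. Proofs of Theorems A and B

Assume (H). Put $\rho_n=\lfloor2^{n-4}/K\rfloor$ and $B_n^*=B(o,3\cdot2^{n-1})$. Choose $n_0$ with $\rho_{n_0}\ge r_1$. Let $n\ge n_0$ and $y\in B_n^*$, and let $u\ge0$ be superharmonic in $B_{n+1}$. By (9) and (10),
$$\min_{B(y,\rho_n)}u\le C\min_{B_n^*}u,\qquad \operatorname{cap}(B_n^*,B_{n+1})\le C\operatorname{cap}(B(y,\rho_n),B_{n+1}).\tag{11}$$
Taking $y=o$ gives $\operatorname{cap}(B_n^*,B_{n+1})\le C\kappa_n$.

Let $v$ be a potential in $B_{n+1}$ that is harmonic in $B_{n+1}\setminus B_n$. By (6), there is $y\in S(o,3\cdot2^{n-1})$ with $v(y)\ge c(m(v)/\kappa_n)^q$. Apply (H) on $B(y,\rho_n)$ and then (11). This gives
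$$v\ge c\,(m(v)/\kappa_n)^q\quad\text{on }B_n^*.\tag{12}$$

### Proof of Theorem B

*Lower bound.* Put $a_n=\min_{B(o,2^n+1)}u$. For $n_0\le n\le N$, let $v$ be the potential in $B_{n+1}$ with $\sigma_v=\sigma_u1_{B_n}$ there. Comparison gives $u\ge a_{n+1}+v$ in $B_{n+1}$. By (12),
$$a_n-a_{n+1}\ge c(\sigma_u(B_n)/\kappa_n)^q.$$
Sum over $n$, and use $u(o)\ge a_{n_0}$ and $u(o)\ge\min_{B_N}u$.

*Upper bound.* We use harmonic replacement on annuli, following Trudinger and Wang [TW]. Put
$$T_n=\{\tfrac58 2^n\le d(o,\cdot)\le\tfrac782^n\},\qquad S_n=S(o,\tfrac342^n),\qquad U_n=\{d(o,\cdot)<\tfrac342^n\}.$$
Let $\tilde u$ be the harmonic replacement of $u$ on $\bigcup_{n=n_0}^NT_n$. Then $0\le\tilde u\le u$, and $\tilde u$ is superharmonic in $B_{N+1}$. Also $\tilde u=u$ on $B_{n_0}$, and $\sigma_{\tilde u}(B_n)=\sigma_u(B_n)$ for $n_0\le n\le N$. Put $M_n=\max_{S_n}\tilde u$.

The maximum principle gives $u(o)\le M_{n_0}$. By (H) and (11), $M_N\le C\min_{B_N}\tilde u\le C\min_{B_N}u$.

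For $n_0<n\le N$, let $v$ be the potential in $U_n$ with $\sigma_v=\sigma_{\tilde u}$ there. Then $m(v)\le\sigma_u(B_n)$, and $\tilde u\le M_n+v$ in $U_n$. If $y\in S_{n-1}$, then $v$ is harmonic in $B(y,K\rho_n)\subset T_{n-1}$. So (H), (5) and (11) give
$$\sigma_u(B_n)\ge(v(y)/H)^{p-1}\operatorname{cap}(B(y,\rho_n),U_n)\ge c\,v(y)^{p-1}\kappa_n.$$
Hence $M_{n-1}\le M_n+C(\sigma_u(B_n)/\kappa_n)^q$. Summing proves (2).

*Converse.* If (2) holds and $h\ge0$ is harmonic in $B_{N+1}$, then $h(o)\le C\min_{B_N}h$. Since $o$ and $N\ge n_0$ are arbitrary, (H) follows. ∎

### Proof of Theorem A

Put $u_n=e_{A\cap B_n}^{B_{n+1}}$. These functions increase with $n$.

*Massiveness implies convergence.* Let $0\le u\le1$ be superharmonic in $B_{N+1}$, with $u=1$ on $A\cap B_N$. Define $a_n$ as above. For $n_0\le n\le N$, comparison gives $u\ge a_{n+1}+(1-a_{n+1})u_n$ in $B_{n+1}$. By (12), $1-a_n\le(1-cW_n)(1-a_{n+1})$. Therefore
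$$1-a_k\le\exp\Big(-c\sum_{n=k}^NW_n\Big)\qquad(n_0\le k\le N).\tag{13}$$
Taking $u=u_N$ and $k=n_0$ proves the lower bound in (1).

If a component of $\Omega$ is massive, its defining function $u$ is superharmonic on $V$ and equals $1$ on $A$. If $\sum W_n$ diverged, (13) would give $a_k=1$ for all $k\ge n_0$. Then $u\equiv1$, a contradiction.

*Convergence implies massiveness.* For $n\le N$ we have $u_n\le u_N$, with equality on $A\cap B_n$. Hence $\sigma_{u_N}\le\sigma_{u_n}$ on $A\cap B_n$. Together with (5), this gives
$$\sigma_{u_N}(B_n)\le\operatorname{cap}(A\cap B_n,B_{n+1}),\qquad\min_{B_N}u_N\le W_N.$$
The upper bound in (1) now follows from (2).

For general $A$, let $n_0\le k<N$, and let $u'$ be the harmonic replacement of $u_N$ in $B_k$. Then $\sigma_{u'}(B_n)$ is zero for $n\le k$ and equals $\sigma_{u_N}(B_n)$ for $n>k$. The minimum principle and (2) give
$$\min_{B_{k+1}}u_N\le u'(o)\le C\sum_{n>k}W_n.$$
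If the series converges, choose $k$ so that the right side is at most $1/2$.

The limit $u=\lim u_N$ takes values in $[0,1]$, is harmonic in $\Omega$, and equals $1$ on $A$. It is at most $1/2$ at some point, which must lie in $\Omega$. On the component $\Omega'$ containing that point, $u<1$ by the strong maximum principle. The function equal to $(1+u)/2$ on $\Omega'$ and to $1$ elsewhere shows that $\Omega'$ is massive. ∎

## 5. Proof of Theorem C

**Lemma 6.** Assume (CP). Let $s\ge1$ and put $\lambda(y)=\operatorname{cap}(B(y,s),B(y,4Ks))$. Let $y_0,\dots,y_J$ satisfy $d(y_j,y_{j+1})\le s$. If $f=1$ on $B(y_0,s)$ and $f=0$ on $B(y_J,s)$, then for some $j$,
$$\lambda(y_j)\le2C_PJ^p\,\mathcal E_{B(y_j,4Ks)}(f).$$

*Proof.* Let $t_j$ be the least $t$ such that $\{f\le t\}\cap B(y_j,s)$ has capacity at least $\lambda(y_j)/2$ in $B(y_j,4Ks)$. By subadditivity, $\{f\ge t_j\}\cap B(y_j,s)$ also has capacity at least $\lambda(y_j)/2$.

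Since $t_0=1$ and $t_J=0$, some $j$ satisfies $t_j-t_{j+1}\ge1/J$. Apply (CP) on $B(y_j,2s)$ with $a=t_{j+1}$ and $b=t_j$. The ball $B(y_j,2Ks)$ lies in both $B(y_j,4Ks)$ and $B(y_{j+1},4Ks)$, so the conclusion holds for $j$ or for $j+1$. ∎

### 5.1. (H) and $(p_0)$ imply (CP) and (CD)

Lemma 1 gives (CP). For (CD), it suffices to prove
$$\operatorname{cap}(B(x,R),B(x,8R))\le C(R/r)^\theta\operatorname{cap}(B(x,r),B(x,8R)),\tag{14}$$
$$\kappa(x,R)\le C\operatorname{cap}(B(x,R),B(x,8R)).\tag{15}$$

If $u\ge0$ is superharmonic at $y$ and $z\sim y$, then $\mu_{yz}(u(z)-u(y))_+^{p-1}\le\mu(y)u(y)^{p-1}$. So $(p_0)$ gives $u(z)\le Cu(y)$. Hence $u=e_{B(x,r)}^{B(x,8R)}$ is at least $c$ on $B(x,\min\{R,\lfloor r\rfloor+r_1\})$. At most $1+\log_2(R/r)$ applications of Proposition 5 give $u\ge c(r/R)^{\log_2\Lambda}$ on $B(x,R)$. Now (5) gives (14).

For bounded $R$, both sides of (15) are comparable to $\mu(x)$, by $(p_0)$. For large $R$, put $s=\lfloor R/(20K)\rfloor\ge r_1$ and write $F^+=F^{+4Ks}$. Apply Lemma 6 to $e_{B(x,R)}^{B(x,8R)}$ along a geodesic starting at $x$. We obtain $y\in B(x,9R)$ with
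$$\lambda(y)\le C\operatorname{cap}(B(x,R),B(x,8R)).$$
Let $\gamma$ be a geodesic from $x$ to $y$, and put
$$F_1=B(x,R)\cup\gamma,\qquad F_2=(\gamma\setminus B(x,3R/2))^+.$$
The set $F_2$ is either empty or contains $y$. By (10), $\operatorname{cap}(F_i,F_i^+)\le C\lambda(y)$ for $i=1,2$.

Since $4Ks\le R/5$, the set $F_2^+$ misses $B(x,R)$, and $F_1^+\setminus F_2\subset B(x,2R)$. Hence $\min\{e_{F_1}^{F_1^+},1-e_{F_2}^{F_2^+}\}$ is a test function for $\kappa(x,R)$. Its energy is at most $C\lambda(y)$, which proves (15). ∎

### 5.2. (CD) and (CP) imply (H)

In this subsection we assume (CD) and (CP), but not $(p_0)$.

**Capacities of balls.** Let $R\ge1/2$. By (CD), $\kappa(x,R)\asymp\operatorname{cap}(B(x,R),B(x,8R))$. The latter is at most $\kappa(x,R')$ for $R\le R'\le2R$, and at most $\kappa(y,2R)$ for $d(x,y)\le R$. Also, (CD) gives $\kappa(x,R')\le C\kappa(x,R)$ for $R\le R'\le 2R$.

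By iteration, $\kappa(y,r')\asymp\kappa(x,r)$ whenever $r,r'\ge1$, $r'\asymp r$ and $d(x,y)\le Cr$. Applying (CD) at $y$ with $R=Mr$, we get, for $r\geq 1$ and $\frac12\le s\le r$,
$$\operatorname{cap}(B(y,s),D)\ge c_M(s/r)^\theta\kappa(x,r)\qquad\text{if }B(y,s)\subset D\subset B(x,Mr).\tag{16}$$
The case $s=1/2$ bounds the capacity of a single vertex from below.

**Metric doubling.** Let $r$ be large, $s=\lfloor r/(40K)\rfloor$ and $f=e_{B(x,r)}^{B(x,2r)}$. Suppose $5r/2<d(x,z)\le3r$. Apply Lemma 6 along a geodesic from $x$ to $z$, starting at distance $\lfloor r\rfloor-s$ from $x$. With (16), this gives a point $y$ such that
$$d(y,z)\le2r+s+1,\qquad\mathcal E_{B(y,4Ks)}(f)\ge c\kappa(x,r)=c\,\mathcal E(f).$$
A maximal $10Ks$-separated set of such points $y$ has at most $1/c$ elements. Every $z$ is within $2r+11Ks\le5r/2$ of one of them. So $B(x,3r)$ is covered by boundedly many balls of radius $5r/2$.

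Iterate this, and use bounded degree at small scales. It follows that, for $s\ge1$, an $s$-separated subset of a ball of radius $Ms$ has at most $C_M$ points.

**Energy estimates.** Let $v$ be subharmonic in a finite set $D$. By convexity and (3),
$$\mathcal E_D(v)\le\mathcal E_D(\tilde v)\qquad\text{if }\tilde v\le v\text{ and }\tilde v=v\text{ off }D.\tag{17}$$
Suppose also that $0\le v\le1$. Let $F\subset D$ and $\varphi=e_F^D$, and take $\tilde v=\min\{v,1-\varphi\}$. On edges meeting $F$ we have $|\nabla\tilde v|\le|\nabla\varphi|$. On all other edges, $|\nabla\tilde v|^p\le|\nabla v|^p+|\nabla\varphi|^p$. So (17) gives
$$\mathcal E_F(v)\le\operatorname{cap}(F,D).\tag{18}$$

We also need Moser's logarithmic estimate. If $h>0$ is harmonic in $D$, then
$$(p-1)\sum_{\text{edges inside }F}\mu_{xy}|\nabla\log h|^p\le\operatorname{cap}(F,D).\tag{19}$$
To prove it, use (3) with the test function $\varphi^ph^{1-p}$. Consider an edge with $a=h(x)>b=h(y)$. Its contribution, divided by $\mu_{xy}$, is
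$$(a-b)^{p-1}\big(\varphi(x)^pa^{1-p}-\varphi(y)^pb^{1-p}\big).$$
This is at most $|\nabla\varphi|^p$, by convexity of $|t|^p$ with weights $b/a$ and $(a-b)/a$. If $x,y\in F$, it is at most $-(p-1)\log^p(a/b)$, by Hölder's inequality for $\int_b^adt/t$. The contributions sum to zero, which gives (19).

The next lemma uses Maz'ya's dyadic truncation.

**Lemma 7.** There is $c_0>0$ with the following property. Let $B$ be a ball of radius at least $1$, let $D\supset KB$ be finite, and let $v\ge0$. Suppose that $F=\{v>0\}\cap B$ satisfies $\operatorname{cap}(F,D)\le c_0\operatorname{cap}(B,D)$. Then:

(a) $\operatorname{cap}(F,KB)\le C\operatorname{cap}(F,D)$.

(b) There is $g\ge0$, vanishing off $KB$, with $g\ge v$ on $B$ and $\mathcal E(g)\le C\mathcal E_{KB}(v)$.

*Proof.* Assume $F\ne\emptyset$. Put $1/c_0=2^p(C_P+2)$, $f=e_F^D$ and $F_0=\{f\le1/2\}\cap B$. Since $\operatorname{cap}(\{f>1/2\},D)\le2^p\operatorname{cap}(F,D)$, subadditivity gives
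$$\operatorname{cap}(F_0,KB)\ge\operatorname{cap}(F_0,D)>2^pC_P\operatorname{cap}(F,D).$$
Apply (CP) to $f$ with $a=1/2$ and $b=1$. The minimum cannot be attained by $F_0$, so
$$\operatorname{cap}(F,KB)\le2^pC_P\operatorname{cap}(F,D)\le\operatorname{cap}(B\setminus F,KB).\tag{20}$$
This proves (a).

For $k\in\mathbb Z$, put $v_k=\min\{(v-2^k)_+,2^k\}$ and $G_k=\{v\ge2^{k+1}\}\cap B\subset F$. By (CP) and (20),
$$\operatorname{cap}(G_k,KB)\le C_P2^{-kp}\mathcal E_{KB}(v_k).$$
Since $\sum_k|\nabla v_k|^p\le|\nabla v|^p$, the function $g=\sup_k2^{k+2}e_{G_k}^{KB}$ satisfies (b). ∎

Next we prove a De Giorgi type lemma in which capacity replaces measure. We glue the local majorants of Lemma 7, in the spirit of Eriksson-Bique's Whitney blending [EB], and then use Widman's hole filling.

**Lemma 8.** For each $\eta>0$ there is $\delta>0$ with the following property. Let $r\ge1$, let $D\supset B(x,Kr)$ be finite, and let $0\le v\le1$ be subharmonic in $B(x,2r)$. If
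$$\operatorname{cap}(\{v>0\}\cap B(x,r),D)\le\delta\operatorname{cap}(B(x,r),D),$$
then $v(x)\le\eta$.

*Proof.* Call $(v,r)$ *$\varepsilon$-sparse* if
$$\operatorname{cap}(\{v>0\}\cap B(x,r),B(x,Kr))\le\varepsilon\kappa(x,r).$$
If $\delta\le c_0$, the given pair is $C\delta$-sparse by Lemma 7(a).

*Claim.* Let $\varepsilon$ be sufficiently small. Suppose that $(v,r)$ is $\varepsilon$-sparse and that $v$ is not identically zero on $B(x,r)$. Then $r'=r/(2K)\ge1$, and $((v-a)_+,r')$ is $Ca^{-p}\varepsilon^2$-sparse for every $a>0$.

To prove the claim, first apply (16) to a single vertex. This gives $\varepsilon^{1/\theta}r\ge c$. So, for a large constant $C_1$, the integer $s=\lceil C_1\varepsilon^{1/\theta}r\rceil$ satisfies $s\le C\varepsilon^{1/\theta}r$. In particular $s\le r'$ when $\varepsilon$ is small. By (16), we can choose $C_1$ so that Lemma 7 applies, with $D=B(x,Kr)$, to every ball in $B(x,r)$ of radius between $s$ and $r$.

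Put $E(t)=\mathcal E_{B(x,t)}(v)$. For an integer $t$ with $Ks+2\le t\le r-Ks$, let
$$\Delta=E(t+Ks)-E(t-Ks-2).$$
Cover $S(x,t)$ by balls $B(z_i,s)$ whose centres form an $s$-separated subset of this sphere. Let $g_i$ be the majorants from Lemma 7(b), and put $g=\max_ig_i$. Then $g\ge v$ on $S(x,t)$, and $g=0$ off $B(x,t+Ks)$. By metric doubling, each edge meets boundedly many of the balls $B(z_i,Ks)$. Hence $\mathcal E(g)\le C\Delta$.

Let $\tilde v=0$ on $B(x,t)$ and $\tilde v=(v-g)_+$ on $\{d(x,\cdot)\ge t\}$. The two definitions agree on $S(x,t)$. By (17),
$$E(t+Ks)\le\mathcal E_{B(x,t+Ks)}(\tilde v)\le2^p(\Delta+\mathcal E(g))\le C\Delta.$$
Consequently $E(\rho-3Ks)\le(1-c)E(\rho)$ for $3Ks\le\rho\le r$. Iterating and using (18), we get
$$E(r/2)\le C\exp(-c\varepsilon^{-1/\theta})E(r)\le C\varepsilon^2\kappa(x,r).$$
Now let $g$ be the majorant from Lemma 7(b) for the ball $B(x,r')$. Testing with $\min\{1,g/a\}$ gives
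$$\operatorname{cap}(\{v>a\}\cap B(x,r'),B(x,Kr'))\le Ca^{-p}E(r/2)\le Ca^{-p}\varepsilon^2\kappa(x,r').$$
This proves the claim.

Apply the claim repeatedly, with
$$r_j=(2K)^{-j}r,\qquad a_j=2^{-j-1}\eta,\qquad\varepsilon_j=2^{-jp}\varepsilon_0.$$
If $\varepsilon_0=C\delta$ is small enough in terms of $\eta$, then $Ca_j^{-p}\varepsilon_j^2\le\varepsilon_{j+1}$ for every $j$. The radii cannot stay at least $1$ forever. So at some stage $(v-\sum_{i<j}a_i)_+$ vanishes on $B(x,r_j)$. Hence $v(x)\le\eta$. ∎

The next proof is the point selection argument of Landis and of Krylov and Safonov.

**Lemma 9.** Let $r\ge1$ and $B(y,r)\subset D\subset B(y,Mr)$. If $v$ is a potential in $D$ that is harmonic in $B(y,r)$, then
$$v(y)\le C_M\big(m(v)/\kappa(y,r)\big)^q.$$

*Proof.* Assume $v(y)>0$. Put $\tau=(m(v)/\kappa(y,r))^q$ and $b=\theta q$. Choose $z\in B(y,r)$ maximizing $(1-d(y,z)/r)^bv(z)$, and call the maximum $Z\tau$. It suffices to bound $Z$.

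Put $\rho=r-d(y,z)$ and $F=\{v>v(z)/2\}$. Then $v\le2^bv(z)$ on $B(z,\rho/2)$. By (5),
$$\operatorname{cap}(F,D)\le(2/Z)^{p-1}(\rho/r)^\theta\kappa(y,r).$$
Since $z\in F$, (16) gives $\rho^\theta\ge c_MZ^{p-1}$. So if $Z$ is large, then $s=\rho/(4K)\ge1$. By (16) again,
$$\operatorname{cap}(F,D)\le C_MZ^{1-p}\operatorname{cap}(B(z,s),D).$$
The function $\min\{1,(v-v(z)/2)_+/(2^bv(z))\}$ is subharmonic in $B(z,2s)$ and equals $2^{-b-1}$ at $z$. For large $Z$, this contradicts Lemma 8 with $\eta=2^{-b-2}$. ∎

**Proof of (H).** Let $r$ be a positive multiple of $4$, and let $h\ge0$ be harmonic in $B(x,12Kr)$. It suffices to show that $h(x)\le C\min_{B(x,r)}h$. Varying the centre then gives (H), with $100K$ in place of $K$. By adding a small constant, we may assume $h>0$.

Let $v$ equal $h$ on $B(x,2r)$, vanish off $B(x,8r)$, and be harmonic in between. Then $0\le v\le h$, so $v$ is a potential in $B(x,8r)$. Put $\kappa=\kappa(x,r)$ and $\tau=(m(v)/\kappa)^q$. Lemma 9 gives
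$$h(x)\le C_2\tau,\qquad v\le C_2\tau\ \text{ on }\{3r\le d(x,\cdot)\le5r\}.$$
By (6), there is $y\in S(x,4r)$ with $v(y)\ge2c_2\tau$, where $c_2>0$ is a constant.

Put $B=B(x,5r)$. Apply the contrapositive of Lemma 8 to $\min\{1,(v-c_2\tau)_+/(C_2\tau)\}$ on $B(y,r/4)$, with $D=KB$ and $\eta=c_2/(2C_2)$. Since $h\ge v$, this and (16) give
$$\operatorname{cap}(\{h\ge c_2\tau\}\cap B,KB)\ge c\kappa.$$
By (19), $\mathcal E_{KB}(\log h)\le C\kappa(x,6Kr)\le C\kappa$. Now apply (CP) to $\log h$. For small $\varepsilon$, the previous display shows that the minimum in (CP) is attained by the sublevel set, so
$$\operatorname{cap}(\{h\le\varepsilon c_2\tau\}\cap B,KB)\le C|\log\varepsilon|^{-p}\kappa.$$
For $z\in B(x,r)$, (16) gives $\operatorname{cap}(B(z,r),KB)\ge c\kappa$. So for a sufficiently small constant $\varepsilon$, Lemma 8 with $\eta=1/2$ applies to $(1-h/(\varepsilon c_2\tau))_+$ on $B(z,r)$. It gives
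$$h(z)\ge\varepsilon c_2\tau/2\ge c\,h(x).$$
This completes the proof of Theorem C. ∎

## 6. Proof of Corollary D, and examples

**Proof of Corollary D(1).** Assume (VD) and (P$_p$). For $B=B(x,R)$ and $t>0$, we have the standard weak-type estimate
$$\mu(\{|f-f_B|>t\}\cap B)\le C(R/t)^p\,\mathcal E_{5B}(f).\tag{21}$$
Here is the proof. For $y$ in the set on the left, telescope the averages of $f$ over the balls $B(y,2^{1-i}R)$, $i\ge0$, which shrink to $\{y\}$. By (VD) and (P$_p$), some ball $B'\subset5B$ centred at $y$ satisfies
$$\mu(B')\le C(R/t)^p\sum_{\text{edges inside }B'}\mu_{xy}|\nabla f|^p.$$
Vitali's covering lemma and (VD) then give (21).

To check (CD), first test with $\varphi_R=\min\{1,(2-d(x,\cdot)/R)_+\}$. This gives $\kappa(x,R)\le R^{-p}\mu(B(x,2R))$. Next let $f=e_{B(x,r)}^{B(x,8R)}$ and $B=B(x,20R)$. The function $f$ vanishes on a ball of radius $R$ inside $B$, so $f_B\le1-c$. Then (21) gives $\mu(B(x,r))\le CR^p\mathcal E(f)$. These two bounds and (VD) give (CD).

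To check (CP) on $B(x,r)$, assume $a=0$, $b=1$ and $0\le f\le1$. Replacing $f$ by $1-f$ if necessary, assume $f_{B(x,2r)}\le1/2$. The function $\psi=(4f-3)_+\varphi_r$ equals $1$ on $\{f=1\}\cap B(x,r)$ and vanishes off $B(x,2r)$. By (21),
$$\mathcal E(\psi)\le C\mathcal E_{B(x,2r)}(f)+Cr^{-p}\mu(\{f>3/4\}\cap B(x,2r))\le C\mathcal E_{B(x,10r)}(f).$$
So (CP) holds with $K=10$, and Theorems C and A apply. ∎

**Proof of Corollary D(2).** A bounded change of the weights changes energies and capacities by bounded factors. It therefore preserves $(p_0)$, (CD), (CP) and the convergence of $\sum W_n$. Apply Theorems C and A, and note that a set is massive exactly when each of its components is. ∎

**Example 1: Theorem A applies without volume doubling.** This is a variant of [GS, Example 6.14]. Let $d>p$. Choose numbers $a_n\ge0$ with $|a_{n+1}-a_n|\le d+1$, containing arbitrarily long runs on which $a_{n+1}=a_n-d-1$. Give an edge of $\mathbb Z^d$ the weight $2^{a_n}$ if its distance from the origin lies in $[2^n-1,2^{n+1}-1)$. The weights are at least $1$, so the graph is not $p$-parabolic.

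On a ball $B(x,r)$ with $r\le|x|/2$, the weights are comparable to a constant. So the Harnack inequality holds on such balls, by Corollary D(1) for $\mathbb Z^d$ with weights comparable to a constant. Chaining around the connected annuli $\{R\le|x|\le2R\}$ and using the maximum principle gives (H) for all balls.

However, let $|x|=2^n$, where $n$ is the end of a run of length $\ell$. Then $\mu(B(x,2|x|))\ge c2^\ell\mu(B(x,|x|/2))$. So (VD) fails.

**Example 2: (CD) alone is not enough.** Join two copies of $\mathbb Z^d$, $d>p$, by an edge between their origins, and use unit weights. A ball of radius $r$ in $\mathbb Z^d$ has capacity at least $cr^{d-p}$ in any finite set, and $\kappa(x,R)\le CR^{d-p}$. So (CD) holds. If $\Omega$ is one of the copies, the same bounds give $W_n\ge c$ for large $n$.

Nevertheless, $\Omega$ is massive. Let $g=\lim_Re_{\{0\}}^{B(0,R)}$ in $\mathbb Z^d$, so that $\sigma_g(0)>0$. The function equal to $g/(1+\sigma_g(0)^q)$ on $\Omega$ and to $1$ on the other copy has the required properties.

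**Example 3: (CP) alone is not enough.** Take $V=\{0,1,2,\dots\}$ with $\mu_{n,n+1}=2^n$. A set with largest element $a$ has capacity at most $2^{a+1}$, by testing with its indicator. If $a<b$ and $|f(a)-f(b)|\ge1$, Hölder's inequality shows that the edges between $a$ and $b$ carry energy at least $c2^a$. Applying these facts to the largest elements of the two level sets gives (CP).

Let $A=\{2^k+1:k\ge1\}$ and $o=0$. The same two facts give $W_n^{p-1}\le C2^{-2^{n-1}}$, so $\sum W_n<\infty$. But every component of $V\setminus A$ is finite, and hence is not massive.
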